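\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dist}{dist}

\title{Singular Brascamp-Lieb integrals on graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove $L^p$ bounds for singular Brascamp-Lieb forms whose functions are indexed by the edges of an arbitrary finite graph. The kernel is a general Calder\'on-Zygmund kernel, its singular subspace is subject only to a necessary transversality condition, and all H\"older exponents $2<p_e<\infty$ are allowed. This gives an algebraic criterion for boundedness in every degree of multilinearity. Complete graphs yield bounded multilinear multipliers on the line whose singular subspaces have almost full dimension, far beyond the rank condition of time-frequency analysis. The proof rests on an entropy estimate for Schur products of Gram matrices under heat flow.
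\end{abstract}

\maketitle

\section{Introduction}

The bilinear Hilbert transform, the twisted paraproduct and the triangular Hilbert transform are dual to trilinear instances of the form
\begin{equation}\label{eq form}
 \Lambda_{\mathbf H}(K,\mathbf f)=\int_H\prod_{e\in E}f_e(\Pi_ex)\,K(\Pi_0x)\,dx\,,
\end{equation}
in which $\Pi_0$ and the $\Pi_e$ are linear maps and $K$ is a singular kernel. Becker, Durcik and Lin \cite{BDL} classified the trilinear forms of this kind. They also showed that from four functions on the classification problem is wild, and they asked whether some other algebraic description could identify bounded forms in that case.

In this article we give such a description for a large class of forms with any number of functions. It is a condition on the subspaces $\ker\Pi_e$, stated in Section \ref{subsec graphic} together with our main result, Theorem \ref{thm main}. Examples are in Section \ref{subsec examples}. Earlier work is discussed in Section \ref{subsec lit}, and the limits of the result in Section \ref{subsec further}.

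\subsection{Singular Brascamp-Lieb forms}
Let $E$ be a finite set. A \emph{datum} $\mathbf H$ consists of finite dimensional Euclidean spaces $H$, $H_0$, $H_e$ and surjective linear maps $\Pi_0:H\to H_0$ and $\Pi_e:H\to H_e$, $e\in E$. An \emph{$l$-Calder\'on-Zygmund kernel} on $H_0$ is a distribution $K$ with
\[
 |\partial^\alpha\widehat K(\xi)|\le|\xi|^{-|\alpha|}\,,\qquad \xi\ne0\,,\quad|\alpha|\le l\,.
\]
We always take $l>\dim H_0$ and assume qualitatively that $\widehat K$ has compact support away from the origin. Then $K$ is integrable. No constant will depend on this support, so the assumption can be removed by the usual limiting argument.

\begin{definition}
Let $\mathbf p=(p_e)_{e\in E}$. The datum $\mathbf H$ is \emph{$\mathbf p$-bounded} if there are $l$ and $C$ such that
\[
 |\Lambda_{\mathbf H}(K,\mathbf f)|\le C\prod_{e\in E}\|f_e\|_{p_e}
\]
for all $l$-Calder\'on-Zygmund kernels $K$ and all Schwartz functions $f_e$.
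\end{definition}

We consider H\"older exponents, $\sum_e1/p_e=1$. For these a necessary condition for boundedness is
\begin{equation}\label{eq transversal}
 H=\ker\Pi_0\oplus\ker\Pi_e\qquad\text{for all }e\in E\,,
\end{equation}
see \cite[Lemma 2.2 and Remark 2.3]{BDL}.

\subsection{Graphic data}\label{subsec graphic}
All graphs are finite and simple and have no isolated vertices.

\begin{definition}
A datum is \emph{graphic} if $E$ is the edge set of a graph $G=(V,E)$ and there are nonzero subspaces $Z_v\subseteq H$, $v\in V$, such that
\[
 \ker\Pi_e=\bigoplus_{v\notin e}Z_v\qquad\text{for all }e\in E\,.
\]
\end{definition}

For graphic data the necessary condition is also sufficient.

\begin{theorem}\label{thm main}
Every graphic datum satisfying \eqref{eq transversal} is $\mathbf p$-bounded for all $\mathbf p$ with
\begin{equation}\label{eq range}
 2<p_e<\infty\,,\qquad\sum_{e\in E}\frac1{p_e}=1\,.
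\end{equation}
\end{theorem}

We will deduce this from the following special case, which explains the terminology. Attach to each vertex a nonzero Euclidean space $X_v$ and put $X=\bigoplus_vX_v$. For an edge $e=\{u,v\}$, also written $uv$, put $X_e=X_u\oplus X_v$ and $x_e=(x_u,x_v)$.

\begin{theorem}\label{thm graph}
Let $G$ be any graph, and let $L\subseteq X$ be a subspace such that $x\mapsto x_e$ is a bijection from $L$ to $X_e$ for every edge $e$. Let $\Pi_0$ be the orthogonal projection onto $L^\perp$. There is $l$ such that for all $\mathbf p$ as in \eqref{eq range} and all $l$-Calder\'on-Zygmund kernels $K$ on $L^\perp$
\begin{equation}\label{eq graph}
 \Big|\int_X\prod_{e\in E}F_e(x_e)\,K(\Pi_0x)\,dx\Big|\le C\prod_{e\in E}\|F_e\|_{p_e}\,,
\end{equation}
where $C$ depends only on $G$, $X$, $L$ and $\mathbf p$.
\end{theorem}

\subsection{Examples}\label{subsec examples}
For the complete graph on four vertices, Theorem \ref{thm graph} bounds the six-linear form
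\begin{multline*}
 \int_{\R^4}F_{12}(x,y)F_{13}(x,x+y+s)F_{23}(y,x+y+s)F_{14}(x,x-y+t)\\
 \times F_{24}(y,x-y+t)F_{34}(x+y+s,x-y+t)K(s,t)\,dx\,dy\,ds\,dt
\end{multline*}
on $L^6(\R^2)^6$. It contains four interlocked triangles.

Theorem \ref{thm main} also applies to functions of one variable.

\begin{corollary}\label{cor line}
Let $n\ge3$ and let $\lambda\in\R^n$ have distinct entries. Put $H=\R^n/\R(1,\dots,1)$, and let $\Pi_0$ be the quotient map from $H$ onto $H/\R\lambda$. Then
\[
 \int_H\prod_{1\le i<j\le n}f_{ij}\Big(\frac{x_i-x_j}{\lambda_i-\lambda_j}\Big)K(\Pi_0x)\,dx
\]
is $\mathbf p$-bounded for all $\mathbf p$ as in \eqref{eq range}.
\end{corollary}

Indeed, one takes the complete graph and lets $Z_v$ be the $v$-th coordinate axis. For $n=3$ this is the bilinear Hilbert transform. In general it is a multiplier form in $m=\binom n2$ functions on $\R$ which is singular along a subspace of dimension $m-n+1$. The ratio of this dimension to $m$ tends to one. Moreover, the squares $(x_i-x_j)^2$ are a basis of the quadratic forms on $H$. So $m$ is the largest number of functions of one variable that a form on $H$ can have without a quadratic modulation symmetry.

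Finally, every trilinear datum with $H_0\ne\{0\}$ that satisfies \eqref{eq transversal} is graphic. Take a triangle, and let $Z_v=\ker\Pi_e$ for the edge $e$ opposite to $v$. The case of this one graph is therefore \cite[Conjecture 1]{BDL} in the range \eqref{eq range}.

\subsection{Comparison with the literature}\label{subsec lit}
The twisted paraproduct arose in the work of Demeter and Thiele \cite{DT10} and was bounded by Kova\v c \cite{Kov12}. It belongs to the path with three edges. Kova\v c \cite{Kov11} treated dyadic paraproducts on all bipartite graphs, with a diagonal singular set. Continuous forms on the four-cycle were estimated by Durcik \cite{Dur15,Dur17}. The work on cubical structures \cite{DT20,DST} contains the four-cycle with general $L$. These papers use the Cauchy-Schwarz inequality to separate two non-adjacent vertices, which is impossible on a triangle.

The closest earlier result is the recent bound of OpenAI \cite{OAI1} for the triangular Hilbert transform. It concerns a single triangle, the kernel $1/t$ and the exponents $(3,3,3)$, and it includes maximal truncations, which we do not consider.

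For functions of one variable, the method of Lacey and Thiele \cite{LT} was extended by Muscalu, Tao and Thiele \cite{MTT} to singular subspaces of dimension less than $m/2$. The variants in \cite{DPT,Zha,Van} stay below the corresponding threshold, and the trilinear Hilbert transform \cite{OAI2} lies on it. Corollary \ref{cor line} is on the threshold for $n=4$ and above it for $n\ge5$. Our symbols are constant along their singular subspace. For general Mikhlin symbols adapted to large subspaces there are counterexamples \cite{Kes}.

Several ideas below are borrowed. Telescoping with Gaussians is due to Durcik \cite{Dur15}, following \cite{Kov12}, and localization of such arguments to trees appears in \cite{Kov12,DST}. From \cite{OAI1} we take the use of a convex trace function of a Gram matrix as an energy for the heat flow. We also take from there the exchange of pure for mixed derivatives after integration over the centers, and the ordering of a cyclic trace by its largest singular value.

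Two new difficulties arise on a general graph. First, the Gram matrix at a vertex is an entrywise product over its neighbors, and their Gaussian centers are linearly dependent. The resulting error terms have no sign. We control them by a hierarchy of entropies in Proposition \ref{prop entropy}. Second, the edges away from the cancellation act as rough weights, and they must contribute to the $L^p$ bound. Both are handled by splitting a cancellative measure into an operator which is small on average and a negligible remainder, see Definition \ref{def splitting}.

\subsection{Further questions}\label{subsec further}
We do not reach exponents $p_e\le2$, although we expect Theorem \ref{thm main} to hold for all $1<p_e<\infty$. We also do not claim that a bounded datum must be graphic. The next case is that of hypergraphs, which includes the simplex Hilbert transforms. There the Gram matrix at a vertex no longer factors over the neighbors, and our argument does not apply.

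\section{Transference: Proof of Theorem \ref{thm main}}

We assume Theorem \ref{thm graph}. Let $X_v=Z_v$, let $X$ be the external direct sum, and let $q:X\to H$ add up the components. For each edge $e$, the map $\Pi_0q$ is a bijection from $\bigoplus_{v\notin e}X_v$ to $H_0$, by \eqref{eq transversal}. Hence $L=\ker(\Pi_0q)$ satisfies the hypothesis of Theorem \ref{thm graph}, and $\Pi_0q$ identifies $L^\perp$ with $H_0$. Also, $\Pi_eqx$ depends only on $x_e$.

For $u\in\ker\Pi_0$ and $R>0$ we apply \eqref{eq graph} to
\[
 F_e^u(x_e)=f_e(\Pi_eu+\Pi_eqx)\one_{|x_e|\le R}\,,
\]
and integrate in $u$. Let $g(t)$ be the integral of $\prod_ef_e\circ\Pi_e$ over $\Pi_0^{-1}(t)$. This is a bounded function. Since $\Pi_e$ is a bijection on $\ker\Pi_0$ and $\dim X_e=\dim L$, H\"older's inequality in $u$ gives
\[
 \Big|\int_X(Kg)(\Pi_0qx)\prod_e\one_{|x_e|\le R}\,dx\Big|\le CR^{\dim L}\prod_e\|f_e\|_{p_e}\,.
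\]
Divide by $R^{\dim L}$ and let $R\to\infty$. By dominated convergence the left side tends to a fixed positive multiple of $|\int Kg|$, and thus of $|\Lambda_{\mathbf H}(K,\mathbf f)|$. \qed

\section{Proof of Theorem \ref{thm graph}}

Condition \eqref{eq range} forces $|E|\ge3$. Suppose first that $G$ is a star with center $a$, and fix $x_a$. The space $\{x\in L:x_a=0\}$ projects bijectively to every other $X_v$. After a translation, the integral in the remaining variables is thus a Coifman-Meyer form \cite{CM}. Its boundedness and H\"older's inequality in $x_a$ give \eqref{eq graph}. From now on $G$ is not a star.

By multilinear interpolation \cite[Chapter 3]{Thi}, it suffices to prove the bound $C\prod_e|A_e|^{1/p_e}$ for functions $|F_e|\le\one_{A_e}$ and all $\mathbf p$ in the open range \eqref{eq range}. Since $K$ is integrable, the form is continuous on $\prod_eL^{p_e}$. We may therefore assume that $|A_e|>0$, and that $F_e$ and $\one_{A_e}$ are real finite linear combinations of indicators of dyadic cubes.

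Partition each $X_v$ into finitely many cells, one of them unbounded, so that these functions are constant on products of cells. All functions of $x_v$ that are integrated below are constant on cells, and we identify a measure on $X_v$ with the vector of its masses on the cells. All Hilbert spaces below are then real and finite dimensional. No constant depends on the number of cells.

\subsection{Decomposition of the kernel}
Call $S\subseteq V$ a \emph{core} if it is a pair of non-adjacent vertices or a triangle. Consider the finitely many monomials $P(\xi)$ obtained by choosing a core $S$ and multiplying one coordinate of $\xi_v$ for each $v\in S$.

A vector $\xi\in L^\perp$ supported on one edge vanishes, because $L$ projects onto $X_e$. A nonempty set of vertices which is not contained in an edge contains a core. Hence the monomials $P$ have no common zero on $L^\perp\setminus\{0\}$.

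Let $\gamma(z,r)$ be the Gaussian probability measure with mean $z$ and covariance $r^2I$. Choose a smooth $\theta$ supported in $[1,2]$ with $\int\theta(t)\,dt/t=1$. On $L^\perp$ we have
\[
 \widehat K(-\xi)=\sum_P\int_0^\infty m_{P,t}(t\xi)P(t\xi)e^{-2\pi^2|t\xi|^2}\frac{dt}t\,,\qquad
 m_{P,t}(\xi)=\frac{\widehat K(-\xi/t)\theta(|\xi|)P(\xi)e^{2\pi^2|\xi|^2}}{\sum_{P'}P'(\xi)^2}\,.
\]
The Fourier transform of $m_{P,t}$ on $L^\perp$ is $O((1+|s|)^{-l})$, uniformly in $t$. So the form is at most a constant times
\begin{equation}\label{eq superposition}
 \sum_P\int_{L^\perp}(1+|s|)^{-l}\int_0^\infty\!\!\int_L|\Delta(z,t)|\,dz\,\frac{dt}t\,ds\,,\qquad
 \Delta(z,t)=\int_X\prod_eF_e(x_e)\prod_vd\eta_v(x_v)\,.
\end{equation}
Here $\eta_v=\gamma(z_v+ts_v,t)$ if $v$ is not in the core $S$ of $P$. For $v\in S$, the signed measure $\eta_v$ is $t$ times the derivative of this Gaussian in the chosen coordinate of its mean.

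We fix $P$ and $s$ and put $\sigma=2+|s|$. From now on $A\lesssim B$ means $A\le C\sigma^CB$, with $C$ depending only on $G$, $X$ and $L$. The symbol $\iint$ stands for integration over $L\times(0,\infty)$ against $dz\,dt/t$. We will show that
\begin{equation}\label{eq goal}
 \iint|\Delta|\lesssim C_{\mathbf p}\prod_e|A_e|^{1/p_e}\,.
\end{equation}
For large $l$ this bounds \eqref{eq superposition} and proves the theorem.

\subsection{Localization}
For $k\in\mathbb N_0^E$ and $\E\subseteq E$ put
\[
 \beta_e=2^{-k_e}\,,\qquad\beta=\min_e\beta_e\,,\qquad\beta_\E=\prod_{e\in\E}\beta_e\,.
\]
For a Lipschitz function $\varphi$ on $L\times(0,\infty)$ put $\Per(\varphi)=\iint(|t\nabla_z\varphi|+|t\partial_t\varphi|)$.

\begin{lemma}\label{lem cutoff}
There is a partition of $L\times(0,\infty)$ into sets $\Omega_k$ with the following property. For each $k$ and $\epsilon>0$ there is a compactly supported Lipschitz function $\varphi\ge0$, equal to $1$ on $\Omega_k\cap\{t\ge\epsilon\}$, such that $\Per(\varphi)\lesssim\min_e|A_e|/\beta_e$ and
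\begin{equation}\label{eq density}
 |A_e\cap B(z_e,Rt)|\lesssim\beta_e(Rt)^{\dim L}\qquad\text{for all }(z,t)\in\operatorname{supp}\varphi\,,\ R\ge1\,,\ e\in E\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $M$ be the uncentered maximal operator on $X_e$. Put $O_{e,j}=\{M\one_{A_e}>2^{-j}\}$ and $\delta_{e,j}(z)=\dist(z_e,X_e\setminus O_{e,j})$. Then $\delta_{e,0}=0$, and $\delta_{e,j}$ increases to infinity with $j$. Let $\Omega_k$ be the set where $\delta_{e,k_e}(z)\le t<\delta_{e,k_e+1}(z)$ for all $e$.

Let $a=\max(\epsilon,\max_e\delta_{e,k_e})$ and $b=\min_e\delta_{e,k_e+1}$. These functions are $1$-Lipschitz. Take a Lipschitz $\chi$ with $\one_{[0,1]}\le\chi\le\one_{[0,2)}$ on $[0,\infty)$, and set $\varphi=\chi(a/t)(1-\chi(2b/t))$. The integrand of $\Per(\varphi)$ is bounded. It vanishes unless $b(z)>0$ and $t$ is comparable to $a(z)$ or $b(z)$. Thus $\Per(\varphi)\lesssim\min_e|O_{e,k_e+1}|\lesssim\min_e|A_e|/\beta_e$. On the support of $\varphi$, the point $z_e$ is within distance $2t$ of the complement of $O_{e,k_e}$. This gives \eqref{eq density}.
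\end{proof}

We fix $k$ and $\varphi$. At a point $(z,t)$ of the support of $\varphi$, put $\mu_v=\gamma(z_v,\sigma t)$, so that $|\eta_v|\lesssim\mu_v$. We write $d\mu$ for the product of the $\mu_v$ over the variables being integrated, and $c\sim v$ if $c$ and $v$ are adjacent. Define weights and measures by
\[
 \omega_v(x_v)=\sum_{c\sim v}\Big(1+\beta_{vc}^{-1}\int\one_{A_{vc}}(x_v,x_c)\,d\mu_c(x_c)\Big)\,,\qquad\nu_v=\omega_v\mu_v\,.
\]
By \eqref{eq density},
\begin{equation}\label{eq mass}
 \int\one_{A_e}\,d\mu\lesssim\beta_e\,,\qquad\nu_v(X_v)\lesssim1\,,\qquad1\le\omega_v\lesssim\beta^{-1}\,.
\end{equation}
These bounds also hold for other Gaussians centered at $z$ whose widths are comparable to $t$ in the sense of $\lesssim$.

The \emph{Gram matrix} at $v$ is the following function of $x,x'\in X_v$:
\begin{multline}\label{eq gram}
 \rho_v(x,x')=\Big(1+\sum_{c\sim v}\beta_{vc}^{-1}\int F_{vc}(x,\cdot)F_{vc}(x',\cdot)\,d\mu_c\Big)\\
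 \times\prod_{c\sim v}\Big(1+\int F_{vc}(x,\cdot)F_{vc}(x',\cdot)\,d\nu_c\Big)\,.
\end{multline}
Inequalities between such kernels are meant in the positive semidefinite order. By Schur's product theorem, entrywise products of positive semidefinite kernels are monotone in each factor. On the diagonal the first factor of \eqref{eq gram} is at most $\omega_v(x)$, and the others are $\lesssim1$. In particular $\rho_v$ has trace $\lesssim1$ as an operator on $L^2(\mu_v)$.

\subsection{Reduction to two propositions}

\begin{definition}\label{def splitting}
Let $\mu$ be a positive measure and $\eta$ a signed measure on a finite set. A \emph{splitting} of $\eta$ consists of a linear operator $B$ and a symmetric bilinear form $R$ such that for all $f,g$
\[
 \eta(fg):=\int fg\,d\eta=\langle Bf,g\rangle_\mu+\langle f,Bg\rangle_\mu+R(f,g)\,.
\]
For $\kappa>0$ and a kernel $\rho=\sum_i\psi_i\otimes\psi_i$, let $\cost_\kappa(\rho,\mu,\eta)$ be the infimum over all splittings of
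\begin{equation}\label{eq cost}
 \sum_i\|B\psi_i\|_\mu^2+\frac1\kappa\sum_{i,j}R(\psi_i,\psi_j)^2\,.
\end{equation}
\end{definition}

We call $\rho$ the \emph{covariance} of the family $(\psi_i)$, and we use the same word when the sum is an integral. Both sums in \eqref{eq cost} depend only on $\rho$ and are monotone in $\rho$. The second remains controlled if its two arguments run through two different families with covariances at most $\rho$. Furthermore,
\begin{equation}\label{eq monotone}
 \rho\lesssim\rho'\ \text{ and }\ \mu'\lesssim\mu\qquad\Longrightarrow\qquad\cost_\kappa(\rho,\mu,\eta)\lesssim\cost_\kappa(\rho',\mu',\eta)\,,
\end{equation}
as one sees by multiplying $B$ by $d\mu'/d\mu$. For $v\in S$ we abbreviate $c_v(\kappa)=\cost_\kappa(\rho_v,\mu_v,\eta_v)$. This is a function of $(z,t)$.

The first proposition says that the total cost over all scales is only logarithmic in the accuracy $\kappa$.

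\begin{proposition}\label{prop entropy}
For $v\in S$ and $0<\kappa\le1$,
\[
 \iint\varphi\,c_v(\kappa)\lesssim\Big(\log\frac2{\kappa\beta}\Big)^4\Per(\varphi)\,.
\]
\end{proposition}

The second is an estimate at a single position and scale. Define $n_0$ by $2^{-n_0}=\beta^3$, and put
\[
 \mathcal D=\sum_{v\in S}\Big(c_v(\beta^6)+\sum_{n\ge n_0}2^{(n_0-n)/2}c_v(2^{-n})\Big)\,.
\]

\begin{proposition}\label{prop single}
On the support of $\varphi$ we have $|\Delta|\lesssim\beta_\E^{1/2}\mathcal D$ for every set $\E$ of two edges, and also for one set $\E=\E_0$ of three edges which depends only on $G$ and $S$.
\end{proposition}

These are proved in Sections \ref{sec entropy} and \ref{sec single}. We now deduce \eqref{eq goal}.

The convex hull of the vectors $\frac12\one_\E$ with $|\E|=2$ is the set $\{\theta\in[0,\frac12]^E:\sum_e\theta_e=1\}$. By \eqref{eq range}, the vector $(1/p_e)$ lies in its relative interior. For small $\delta>0$ the vector $(1/p_e+\delta)$ is therefore a convex combination of these vectors and of $\frac12\one_{\E_0}$, the latter with coefficient $2|E|\delta$. Taking the corresponding geometric mean in Proposition \ref{prop single} gives $|\Delta|\lesssim\mathcal D\prod_e\beta_e^{1/p_e+\delta}$.

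Proposition \ref{prop entropy} gives $\iint\varphi\mathcal D\lesssim(1+|k|)^4\Per(\varphi)$. We use Lemma \ref{lem cutoff} and let $\epsilon\to0$ to obtain
\[
 \iint_{\Omega_k}|\Delta|\lesssim(1+|k|)^4\prod_e\beta_e^{1/p_e+\delta}\prod_e\Big(\frac{|A_e|}{\beta_e}\Big)^{1/p_e}
 =(1+|k|)^4\,2^{-\delta\sum_ek_e}\prod_e|A_e|^{1/p_e}\,.
\]
Summing in $k$ proves \eqref{eq goal}.

\section{The entropy estimate: Proof of Proposition \ref{prop entropy}}\label{sec entropy}

Throughout this section
\[
 \ell=\log\frac2{\kappa\beta}\,,\qquad\Theta(\lambda)=(\kappa+\lambda)\log\Big(1+\frac\lambda\kappa\Big)-\lambda\,.
\]

\subsection{Derivatives of the entropy}
Let $T$ be a real matrix whose rows and columns carry positive measures $\nu$ and $\nu'$. We view it as an operator from $L^2(\nu')$ to $L^2(\nu)$. Norms of operators are Hilbert-Schmidt norms unless stated otherwise, and we assume $\|T\|\lesssim1$. Let $\rho=TT^*$ have eigenvalues $\lambda_i$, and put
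\[
 \Phi=\tr\Theta(TT^*)=\tr\Theta(T^*T)\,.
\]
This is a regularized von Neumann entropy with the opposite sign, and $0\le\Phi\lesssim\ell$. For a function $m$ on the rows, let $m_{ij}$ be the matrix of multiplication by $m$ in the left singular vectors of $T$, and set
\[
 Q(m)=\sum_{i,j}\frac{\lambda_i\lambda_j}{\kappa+\lambda_i+\lambda_j}\,m_{ij}^2\,.
\]
For a function on the columns we use the right singular vectors instead.

\begin{lemma}\label{lem matrix}
Let $m$ be a function on the rows and $m'$ a function on the columns. The following statements and their transposes hold.
\begin{enumerate}
 \item[i)] $\cost_\kappa(\rho,\nu,m\nu)\le Q(m)\le\|mT\|^2$.
 \item[ii)] Along $\epsilon\mapsto(1+\epsilon m)\nu$, at $\epsilon=0$, we have $|\Phi'|\lesssim\ell\int|m(x)|\rho(x,x)\,d\nu(x)$ and $Q(m)\le\Phi''\lesssim\ell\,Q(m)$.
 \item[iii)] The mixed derivative of $\Phi$ along $(1+\epsilon m)\nu$ and $(1+\epsilon'm')\nu'$ has absolute value $\lesssim\ell\,Q(m)^{1/2}\|Tm'\|$.
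 \item[iv)] The Hessian $\mathcal Q$ of $\tr\Theta$ at $\rho$ is positive semidefinite and satisfies $\mathcal Q(A,A)\le\|A\|^2/\kappa$. If $A=\dot TT^*+T\dot T^*$, then $\mathcal Q(A,A)\lesssim\ell\|\dot T\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in an eigenbasis of $\rho$. For i) take
\[
 B_{ij}=\frac{\lambda_im_{ij}}{\kappa+\lambda_i+\lambda_j}\,,\qquad R_{ij}=\frac{\kappa\,m_{ij}}{\kappa+\lambda_i+\lambda_j}\,.
\]
This is a splitting, and \eqref{eq cost} equals $\sum\lambda_jB_{ij}^2+\kappa^{-1}\sum\lambda_i\lambda_jR_{ij}^2\le Q(m)$. Also $Q(m)\le\sum\lambda_jm_{ij}^2\le\|mT\|^2$.

Write $f^{[1]}$ for the first divided difference of $f$, and $\lambda_{ij}=\max(\lambda_i,\lambda_j)$. The formula for derivatives of matrix functions \cite[Chapter V]{Bha} gives $\mathcal Q(A,A)=\sum(\Theta')^{[1]}(\lambda_i,\lambda_j)A_{ij}^2$. Since $\Theta'(\lambda)=\log(1+\lambda/\kappa)$ and $\lambda_i\lesssim1$,
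\[
 \frac1{\kappa+\lambda_{ij}}\le(\Theta')^{[1]}(\lambda_i,\lambda_j)\lesssim\frac\ell{\kappa+\lambda_{ij}}\,,\qquad(\Theta')^{[1]}\le\frac1\kappa\,.
\]
For $A=\dot TT^*+T\dot T^*$ we have $A_{ij}=\lambda_j^{1/2}\dot T_{ij}+\lambda_i^{1/2}\dot T_{ji}$, and iv) follows.

The variation in ii) changes $T^*T$ into $T^*T+\epsilon T^*mT$, and $T^*mT$ has entries $(\lambda_i\lambda_j)^{1/2}m_{ij}$. This gives the bounds for $\Phi''$. Moreover $\Phi'=\tr(m\vartheta(\rho))$ with $\vartheta(\lambda)=\lambda\Theta'(\lambda)$, and $0\le\vartheta(\rho)\lesssim\ell\rho$.

Differentiating once more along the columns, we find that the derivative in iii) equals
\[
 \sum_{i,j}\vartheta^{[1]}(\lambda_i,\lambda_j)(\lambda_i\lambda_j)^{1/2}m_{ij}m'_{ij}\,,\qquad\text{where }\ 0\le\vartheta^{[1]}(\lambda_i,\lambda_j)\lesssim\frac{\ell\lambda_{ij}}{\kappa+\lambda_{ij}}\,.
\]
By Cauchy-Schwarz this is $\lesssim\ell\,Q(m)^{1/2}(\sum\lambda_{ij}m_{ij}'^2)^{1/2}\lesssim\ell\,Q(m)^{1/2}\|Tm'\|$.
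\end{proof}

\subsection{Heat flow on a tree}
Our energies depend on several Gaussian measures, some of which live on the same space $X_v$. We treat each occurrence of a measure as a separate argument and call it a \emph{slot}. A slot $y$ lies over a vertex of $G$ and carries a measure $\mu_y=\gamma(z_y,\sigma_yt)$ with $1\le\sigma_y\lesssim1$.

Let $D_y$ denote $t$ times the derivative in any one coordinate of $z_y$. For a smooth function $\Phi$ of the vectors $\mu_y$, let $\mathcal H_y$ be its second derivative with respect to $\mu_y$ in the direction $D_y\mu_y$, summed over these coordinates. After differentiating we always set $z_y=z_v$, where $z\in L$ and $y$ lies over $v$.

\begin{lemma}\label{lem heat}
Suppose that there are at least two slots, and that they form a tree in which adjacent slots lie over adjacent vertices. Suppose that $\mathcal H_y\ge0$ and $|\Phi|+|D_y\Phi|\lesssim\ell$ on the support of $\varphi$, for all $y$. Then
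\[
 \iint\varphi\sum_y\mathcal H_y\lesssim\ell\Per(\varphi)+\sum\iint\varphi\,|D_yD_w\Phi|\,,
\]
where the last sum is over distinct non-adjacent slots $y,w$ and their coordinates.
\end{lemma}

\begin{proof}
The heat equation $t\partial_t\mu_y=\sigma_y^2\sum D_y^2\mu_y$ and the chain rule give
\begin{equation}\label{eq heat}
 \sum_y\sigma_y^2\mathcal H_y=-t\partial_t\Phi+\sum_y\sigma_y^2\sum D_y^2\Phi\,.
\end{equation}
Let $D_\tau$ denote $t$ times the derivative along a vector $\tau\in L$, acting in all slots at once. Call two second order operators equivalent if they differ by a combination of terms $D_\tau D_y$.

If $y,w$ are adjacent, then $L$ projects onto the sum of their two spaces. Hence each $D_y$ and each $D_w$ is, up to some $D_\tau$, a combination of derivatives in slots other than $y$ and $w$.

Choose a root, and let $y$ have parent $w$. By the previous observation, $D_yD_w$ and $D_y^2$ are equivalent to combinations of operators $D_yD_{w'}$ in which $w'\ne y$ is a child of $y$ or is not adjacent to $y$. By induction from the leaves, they are equivalent to combinations of products over distinct non-adjacent slots. The same follows for the root $y$, since $D_y^2$ is equivalent to a combination of the $D_yD_{w'}$ with $w'\ne y$.

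Insert these identities in \eqref{eq heat} and integrate against $\varphi$. In the terms $t\partial_t\Phi$ and $D_\tau D_y\Phi$ we integrate by parts once, and they contribute $\lesssim\ell\Per(\varphi)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop entropy}}
We first remove the shift. Choose $q\in L$ with $q_v=s_v$ and $|q|\le C|s|$, and put $z'=z+tq$. Then $\eta_v$ is $t$ times a derivative of $\gamma(z_v',t)$. Moreover $\gamma(z_v',t)\lesssim\mu_v$, and $\mu_c\lesssim\gamma(z_c',2\sigma t)$ for every vertex $c$. The function $\varphi(z'-tq,t)$ still satisfies \eqref{eq density}, and its perimeter is $\lesssim\Per(\varphi)$.

We drop the primes and use \eqref{eq monotone}. It then suffices to treat
\[
 \cost_\kappa(\rho,\mu_0,D_0\mu_0)\,,\qquad\mu_0=\gamma(z_v,t)\,,
\]
where $\rho$ is given by \eqref{eq gram} with all Gaussians of width $2\sigma t$.

We call $\mu_0$ the \emph{row slot}. Each measure $\mu_c$ displayed in \eqref{eq gram}, including the one in $\nu_c=\omega_c\mu_c$, is a \emph{neighbor slot} and is joined to the row slot. Each measure inside a weight $\omega_c$ is a \emph{weight slot} and is joined to the slot which that weight multiplies. This defines a tree as in Lemma \ref{lem heat}.

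In the three steps below, the bounds on $\Phi$ and $D_y\Phi$ required in Lemma \ref{lem heat} follow from \eqref{eq mass} and, for the entropies, from Lemma \ref{lem matrix} ii). Here one uses that $|D_y\mu_y|\lesssim\gamma(z_y,2\sigma_yt)$.

\smallskip
\emph{Step 1: Weights.} Let $w$ be a weight slot in a weight $\omega$ which multiplies the slot $y$. Put
\[
 b_w=\sum\int\frac{(D_w\omega)^2}\omega\,d\mu_y\,,
\]
with the sum over the coordinates of $z_w$. Let $d\ge1$ be the summand of $\omega$ that contains $w$, and apply Lemma \ref{lem heat} to $\Phi=\int d\log d\,d\mu_y$. There are only two slots, and they are adjacent. Since $\mathcal H_y=0$ and $\mathcal H_w\ge b_w$, we obtain
\begin{equation}\label{eq fisher}
 \iint\varphi\,b_w\lesssim\ell\Per(\varphi)\,.
\end{equation}

\smallskip
\emph{Step 2: One edge.} Let $y$ be a neighbor slot over $c$. We associate with it a matrix $T$ as follows.
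\begin{itemize}
 \item If $y$ is in the first factor of \eqref{eq gram}, let $T=\beta_{vc}^{-1/2}F_{vc}$, with row measure $\mu_0$ and column measure $\mu_y$.
 \item Otherwise let $T=F_{vc}$, with row measure $\omega_v\mu_0$ and column measure $\omega_c\mu_y$. Here $\omega_v$ is built from new weight slots of width $2\sigma t$, joined to the row slot.
\end{itemize}
In both cases $\|T\|\lesssim1$. We apply Lemma \ref{lem heat} to the entropy $\Phi$ of $T$.

The row and column measures are affine in each slot. So by Lemma \ref{lem matrix} ii), each $\mathcal H_{y'}$ is at least the sum of the quantities $Q(m)$, where $m$ runs through the logarithmic derivatives of the affected measure in the slot $y'$. For a weight slot $w$ we have $m=D_w\omega/\omega$. The square of the norm of $T$ multiplied by $m$ is then $\lesssim b_w$, by \eqref{eq mass}.

Every non-adjacent pair contains a weight slot $w$. If the other slot $y'$ acts on the opposite side of $T$, then Lemma \ref{lem matrix} iii) gives
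\begin{equation}\label{eq mixed weight}
 |D_{y'}D_w\Phi|\lesssim\ell\,\mathcal H_{y'}^{1/2}b_w^{1/2}\,.
\end{equation}
If it acts on the same side, then it is another weight slot, and the two enter the measure additively. Thus $D_{y'}D_w\Phi$ is a polarized second derivative, and \eqref{eq mixed weight} follows from parts i) and ii). We absorb $\mathcal H_{y'}$ into the left side of Lemma \ref{lem heat} and use \eqref{eq fisher}. This yields $\iint\varphi\mathcal H_y\lesssim\ell^3\Per(\varphi)$.

We use this with $\kappa$ replaced by $\kappa_1=\kappa^2\beta^4$, which changes $\ell$ by a bounded factor. Denote the resulting $\mathcal H_y$ by $b_y$. Then for all slots other than the row slot
\begin{equation}\label{eq budget}
 \iint\varphi\,b_y\lesssim\ell^3\Per(\varphi)\,.
\end{equation}

\smallskip
\emph{Step 3: The product.} Write the factors of \eqref{eq gram} as $\rho^a(x,x')=\langle\Psi^a(x),\Psi^a(x')\rangle$. The vector $\Psi^a(x)$ consists of a component $1$ and of the relevant functions $F_{vc}(x,\cdot)$ or $\beta_{vc}^{-1/2}F_{vc}(x,\cdot)$. Then $\rho=TT^*$, where $T$ has row measure $\mu_0$ and rows $T(x)=\bigotimes_a\Psi^a(x)$. Its column measure is affine in each slot. Let $\Phi$ be the entropy of $T$.

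Let $y$ be a slot in the factor $a$. We claim that
\begin{equation}\label{eq first variation}
 D_y\rho^a(x,x')=\langle\dot\Psi_y(x),\Psi^a(x')\rangle+\langle\Psi^a(x),\dot\Psi_y(x')\rangle+r_y(x,x')\,,
\end{equation}
where, if $\dot T_y$ denotes $T$ with $\Psi^a$ replaced by $\dot\Psi_y$,
\begin{equation}\label{eq small}
 \|\dot T_y\|^2\lesssim b_y\,,\qquad\|r_y\|_{L^2(\mu_0\otimes\mu_0)}^2\le\kappa_1b_y\,.
\end{equation}
For a weight slot, take $r_y=0$ and multiply the nonconstant part of $\Psi^a$ by $D_y\omega/2\omega$. Then $\|\dot\Psi_y(x)\|^2\le b_y$ for every $x$.

For a neighbor slot, take the splitting $(B,R)$ which Lemma \ref{lem matrix} i) provides on the columns of the matrix in Step 2. Let $\dot\Psi_y(x)$ be the image under $B$ of the $x$-th row of that matrix, and let $r_y(x,x')$ be the value of $R$ on two rows. The product of the diagonals of the other factors is $\lesssim1$ if $a$ is the first factor, and $\lesssim\omega_v(x)$ otherwise. This matches the row measures chosen in Step 2, so \eqref{eq small} follows.

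Next we show that for distinct non-adjacent slots $y,w$, neither of them the row slot,
\begin{equation}\label{eq mixed}
 |D_yD_w\Phi|\lesssim\ell\,(b_y+b_w)\,.
\end{equation}
With $J=\Theta'(\rho)$ we have
\[
 D_yD_w\Phi=\mathcal Q(D_y\rho,D_w\rho)+\tr(J\,D_yD_w\rho)\,.
\]
Any product of distinct factors $\rho^a$ is pointwise $\lesssim\beta^{-1}$ in absolute value. So $D_y\rho$ differs from $\dot T_yT^*+T\dot T_y^*$ by a kernel of norm $\lesssim\beta^{-1}\|r_y\|_2$. By Lemma \ref{lem matrix} iv) and \eqref{eq small}, the first term obeys \eqref{eq mixed}.

If $y$ and $w$ belong to the same factor, then they enter it additively, and $D_yD_w\rho=0$. Otherwise we insert \eqref{eq first variation} in both factors. Since $0\le J\le\rho/\kappa$, the kernel of $J$ is pointwise $\lesssim(\kappa\beta)^{-1}$. The first two terms in \eqref{eq first variation} have $L^2(\mu_0\otimes\mu_0)$ norm $\lesssim b_y^{1/2}$, because all factors are at least $1$ on the diagonal. Hence the terms containing $r_y$ or $r_w$ contribute
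\[
 \lesssim\kappa^{-1}\beta^{-2}\kappa_1^{1/2}(b_y+b_w)=b_y+b_w\,.
\]
What remains is
\[
 2\tr(J\dot T_y\dot T_w^*)+2\tr(JT\ddot T^*)\,,
\]
where $\ddot T$ is $T$ with both replacements made. The first trace is $\lesssim\ell\|\dot T_y\|\|\dot T_w\|$ in absolute value. For the second we use that $J$ commutes with $\rho$, so that $J\rho J\lesssim\ell^2\rho$. On the diagonal this says
\[
 \|(JT)(x)\|\lesssim\ell\,\|T(x)\|\qquad\text{for every }x\,.
\]
Since the rows are tensor products, $\|T(x)\|\|\ddot T(x)\|=\|\dot T_y(x)\|\|\dot T_w(x)\|$. Integrating in $x$, we bound the second trace by $\ell\|\dot T_y\|\|\dot T_w\|$ as well. This proves \eqref{eq mixed}.

The only other non-adjacent pairs consist of the row slot and a weight slot $w$. For these \eqref{eq mixed weight} holds, again by Lemma \ref{lem matrix} iii). Now Lemma \ref{lem heat}, absorption and \eqref{eq budget} give $\iint\varphi\mathcal H_0\lesssim\ell^4\Per(\varphi)$. By Lemma \ref{lem matrix} i) and ii) we have $\cost_\kappa(\rho,\mu_0,D_0\mu_0)\le\mathcal H_0$, which completes the proof. \qed

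\section{The single scale estimate: Proof of Proposition \ref{prop single}}\label{sec single}

We fix $(z,t)$ in the support of $\varphi$ and a set $\E$ of at most three edges, so that $\beta_\E\ge\beta^3$. We abbreviate $c_v=c_v(\beta^6)$. Splittings are always chosen to attain the relevant cost up to an arbitrarily small error, which we suppress. For $\T\subseteq\E$ and a vertex $v$ put
\[
 W_{\T,v}=\prod_{e\in\T,\ v\notin e}\one_{A_e}(x_e)\,.
\]

\subsection{Truncations and stars}
For each edge $e=vc$ take the singular value decomposition
\[
 F_e=\sum_i\alpha_i\,a_i(x_v)b_i(x_c)\,.
\]
We take it with respect to $\mu_v,\mu_c$ if $e\in\E$, and with respect to $\nu_v,\nu_c$ if $e\notin\E$. A \emph{truncation} $F_e'$ is any partial sum, including $F_e$ itself. It arises from $F_e$ by an orthogonal projection in either variable. Hence, by \eqref{eq mass},
\begin{equation}\label{eq truncation}
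 \int F_e'^2\,d\mu\lesssim\beta_e\quad\text{if }e\in\E\,,\qquad\sup_{x_c}\int F_e'(\cdot,x_c)^2\,d\nu_v\lesssim1\quad\text{if }e\notin\E\,.
\end{equation}
Moreover, the covariance of the functions $F_e'(\cdot,x_c)$, taken with the measure on $X_c$ used in the decomposition, is a partial sum of $\sum_i\alpha_i^2a_i\otimes a_i$. It is therefore at most that of $F_e$.

\begin{lemma}\label{lem covariance}
Let $N$ be a set of neighbors of $v$, and let $\psi=\prod_{c\in N}F_{vc}'(\cdot,x_c)$ be a product of truncations.
\begin{enumerate}
 \item[i)] We have $\int\psi\otimes\psi\,d\mu\le\rho_v$. This remains true if one factor is replaced by a family $(\alpha_ia_i)_i$ from its singular value decomposition, and we sum in $i$.
 \item[ii)] Let $\T\subseteq\E$ consist of pairwise disjoint edges. Suppose that it contains all edges of $\E$ from $v$ to $N$, no other edge at $v$, and no edge with both ends in $N$. Then $\int\psi\otimes\psi\,W_{\T,v}\,d\mu\lesssim\beta_\T\rho_v$.
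\end{enumerate}
\end{lemma}

\begin{proof}
In i) the covariance is an entrywise product over $c\in N$. Since $\mu_c\le\nu_c$, each factor is at most the corresponding factor in the second line of \eqref{eq gram}.

In ii) we first integrate the variables outside $N$. An edge $e$ in $W_{\T,v}$ gives $\lesssim\beta_e$ if it misses $N$, and at most $\beta_e\omega_c(x_c)$ if it meets $N$ in $c$. In the latter case $vc\notin\E$, so the weight $\omega_c$ is allowed for. There is at most one edge $vc\in\E$ with $c\in N$. It carries no weight, and its covariance is at most $\beta_{vc}$ times the first factor of \eqref{eq gram}. Schur's product theorem completes the proof.
\end{proof}

Suppose that $v\in S$ and that two families $(\psi_i)$, $(\psi_j')$ have covariances at most $\rho_v$, both of operator norm at most $\lambda$ on $L^2(\mu_v)$. Then $\sum_j\langle B\psi_i,\psi_j'\rangle^2\le\lambda\|B\psi_i\|^2$, and likewise with the families exchanged. Hence
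\begin{equation}\label{eq two families}
 \sum_{i,j}\eta_v(\psi_i\psi_j')^2\lesssim(\lambda+\kappa)\,c_v(\kappa)\,.
\end{equation}

Call $\T\subseteq\E$ \emph{admissible at $v$} if it contains all edges of $\E$ at $v$, there are at most two of these, and distinct edges of $\T$ can meet only in $v$.

\begin{lemma}\label{lem star}
Let $v\in S$ and let $\T$ be admissible at $v$. Put $\delta_v=\eta_v\big(\prod_{c\sim v}F_{vc}'(\cdot,x_c)\big)$, where $F_{vc}'=F_{vc}$ except for at most two truncated edges. Then
\[
 \int\delta_v^2\,W_{\T,v}\,d\mu\lesssim\beta_\T\,c_v\,.
\]
\end{lemma}

\begin{proof}
We color $V\setminus\{v\}$ with two colors so that the following pairs get different colors:
\begin{itemize}
 \item the ends of each edge of $\T$ that avoids $v$;
 \item the far ends of the edges of $\T$ at $v$, if there are two;
 \item the far ends of the truncated edges, if there are two.
\end{itemize}
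The pairs of the first two kinds are disjoint, and one further pair cannot create an odd cycle. So such a coloring exists. Let $\psi$ and $\psi'$ be the products of the $F_{vc}'(\cdot,x_c)$ over the two color classes. Then
\[
 |\delta_v|\le\|B\psi\|\|\psi'\|+\|\psi\|\|B\psi'\|+|R(\psi,\psi')|\,.
\]
As $\psi$ and $\psi'$ depend on different variables, Lemma \ref{lem covariance} i) gives $\int R(\psi,\psi')^2\,d\mu\le\beta^6c_v\le\beta_\T c_v$. By symmetry it remains to treat the first term.

The product $\psi'$ contains at most one truncated edge and at most one edge of $\T$. If it contains no edge of $\T$, then $\|\psi'\|\lesssim1$ by \eqref{eq truncation}, and Lemma \ref{lem covariance} ii) applied to $\psi$ finishes the proof.

Suppose that it contains $e=vy\in\T$. The variable $x_y$ occurs neither in $\psi$ nor in $W_{\T,v}$, and we integrate it first. We claim that $\int\|\psi'\|^2\,d\mu_y\lesssim\beta_e$, uniformly in the other variables. If no edge of $\psi'$ other than $e$ is truncated, this is the first bound in \eqref{eq truncation}. Otherwise $e$ is not truncated, and the claim follows from $\int F_e^2\,d\mu_y\le\beta_e\omega_v$ and the second bound in \eqref{eq truncation}. Now apply Lemma \ref{lem covariance} ii) to $\psi$ and $\T\setminus\{e\}$.
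\end{proof}

\subsection{Two non-adjacent vertices}
Let $S=\{u,v\}$. Suppose that $\E$ is the disjoint union of a set $\T$ admissible at $u$ and a set $\T'$ admissible at $v$. Integrating first in $x_u$ and $x_v$, and using Cauchy-Schwarz and Lemma \ref{lem star}, we obtain
\[
 |\Delta|\lesssim\int|\delta_u||\delta_v|\,W_{\T,u}W_{\T',v}\,d\mu\lesssim\beta_\E^{1/2}(c_uc_v)^{1/2}\,.
\]
Any set of two edges has such a partition. If both edges contain $u$, or both contain $v$, keep them together. Otherwise separate them.

It remains to find $\E_0$. If one of the two vertices has degree at least two, take two edges at that vertex and one at the other. Otherwise let $uu'$ and $vv'$ be the only edges at $u$ and $v$. If a third edge avoids $u'$, put it in $\T$ together with $uu'$, and let $\T'=\{vv'\}$. Proceed symmetrically if a third edge avoids $v'$.

In the remaining case all other edges contain $u'$ and $v'$. Since $G$ is not a star, it is the path $u,u',v',v$. Then $\delta_u$ depends only on $x_{u'}$ and $\delta_v$ only on $x_{v'}$, so
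\[
 |\Delta|\lesssim\int|\delta_u||\delta_v|\one_{A_{u'v'}}\,d\mu\lesssim\beta_{u'v'}^{1/2}\|\delta_u\|_2\|\delta_v\|_2\,.
\]
Lemma \ref{lem star} gives the required bound with $\E_0=E$.

\subsection{Triangles}
Let $S=\{1,2,3\}$, and let $\E_0$ consist of the three edges of this triangle. Assume that $|\E|=2$ or $\E=\E_0$. For $j\in S$ let $g_j$ be the product of the $F_{jc}$ over the neighbors $c\notin S$, so that $|g_j|\le1$.

On each edge of the triangle write $F=F^{\rm hi}+F^{\rm lo}$, where $F^{\rm hi}$ collects the terms with $\alpha_i^2>\beta^3$. Expanding $F^{\rm lo}=F-F^{\rm hi}$ shows that $\Delta$ is the sum of the term with three functions $F^{\rm lo}$ and of seven signed terms. In each of the seven, every edge of the triangle carries $F$ or $F^{\rm hi}$, and at least one carries $F^{\rm hi}$.

\subsubsection{Small singular values}
We sort the first term by the largest dyadic range of singular values that occurs. It becomes a sum over $n\ge n_0$ of three terms of the following kind. One function, say $F_{12}'=\sum\alpha_ia_ib_i$, has $2^{-n-1}<\alpha_i^2\le2^{-n}$. The other two are truncations with squared singular values at most $2^{-n}$.

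Integrating first in $x_1$ and $x_2$, we bound such a term by
\[
 \sum_i\alpha_i\int|\eta_1(a_ig_1F_{13}')|\,|\eta_2(b_ig_2F_{23}')|\,d\mu\lesssim2^{n/2}(I_1I_2)^{1/2}\,,
\]
where $I_1=\sum_i\int\eta_1(\alpha_ia_i\cdot g_1F_{13}')^2\,d\mu$ and $I_2$ is analogous.

The families $(\alpha_ia_i)$ and $g_1F_{13}'$ have covariances at most $\rho_1$, by Lemma \ref{lem covariance} i). These covariances have operator norm at most $2^{-n}$ on $L^2(\mu_1)$, because $|g_1|\le1$ and $\mu_j\le\nu_j$. Thus \eqref{eq two families} gives $I_1\lesssim2^{-n}c_1(2^{-n})$, and similarly for $I_2$. The sum over $n\ge n_0$ is $\lesssim2^{-n_0/2}\mathcal D\le\beta_\E^{1/2}\mathcal D$.

\subsubsection{A large singular value}
Consider one of the seven terms, with truncations $F'$ on the triangle and $F_e'=F_e$ elsewhere. We may assume $F_{12}'=F_{12}^{\rm hi}$.

Call a vertex of $S$ \emph{obstructed} if $\E$ consists of two edges joining the other two vertices of $S$ to a common vertex outside $S$. At most one vertex is obstructed. Exchanging $1$ and $2$ if necessary, we may assume that $1$ is not.

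\begin{lemma}\label{lem coloring}
There is a partition of $V\setminus\{1\}$ into $N_2\ni2$ and $N_3\ni3$ with the following property. For both orderings $(j,m)$ of $\{2,3\}$, the set $\E$ is a disjoint union $\T\cup\T'$, where $\T'$ is admissible at $m$, and $\T$ satisfies the hypothesis of Lemma \ref{lem covariance} ii) for $v=1$ and the set of neighbors of $1$ in $N_j$.
\end{lemma}

\begin{proof}
If $\E=\E_0$, take any partition and $\T=\{1j\}$. Let $|\E|=2$. We choose the partition so that it separates
\begin{enumerate}
 \item[a)] the vertices $2$ and $3$;
 \item[b)] the ends of each edge of $\E$ that avoids $1$;
 \item[c)] the far ends of the two edges of $\E$, if both contain $1$.
\end{enumerate}
These are at most three pairs. They do not form a triangle, because $1$ is not obstructed. So such a partition exists.

An edge of $\E$ from $1$ to $N_j$ is assigned to $\T$. An edge that contains $m$, or goes from $1$ to $N_m$, is assigned to $\T'$. By b), any other edge may be put in either set. If the two edges have not been assigned to the same set, we put them in different sets, and all requirements hold.

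By c) they cannot both have been assigned to $\T$. Suppose that both have been assigned to $\T'$. We must check that they can meet only in $m$. This is clear if both contain $m$. Otherwise one of them is $1y$ with $y\in N_m\setminus\{m\}$. By c) the other avoids $1$, so it contains $m$. By b) it is not $ym$. Hence the two edges are disjoint.
\end{proof}

Let $\psi_j$ be the product of the $F_{1c}'(\cdot,x_c)$ over the neighbors $c\in N_j$. The integral in $x_1$ is
\[
 \eta_1(\psi_2\psi_3)=\langle B\psi_2,\psi_3\rangle_{\mu_1}+\langle B\psi_3,\psi_2\rangle_{\mu_1}+R(\psi_2,\psi_3)\,.
\]
Consider the contribution of $\langle B\psi_j,\psi_m\rangle_{\mu_1}$. The function $B\psi_j$ does not depend on $x_m$. So we may integrate in $x_m$ first, which produces the function $\delta_m$ of Lemma \ref{lem star}. All remaining edges are untruncated and are bounded by the indicators of their sets. With $\T,\T'$ from Lemma \ref{lem coloring}, the contribution is
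\begin{align*}
 &\lesssim\int|B\psi_j|\,|\delta_m|\,W_{\T,1}W_{\T',m}\,d\mu\\
 &\le\Big(\int\|B\psi_j\|_{\mu_1}^2W_{\T,1}\,d\mu\Big)^{1/2}\Big(\int\delta_m^2W_{\T',m}\,d\mu\Big)^{1/2}
 \lesssim\beta_\E^{1/2}(c_1c_m)^{1/2}\,,
\end{align*}
by Lemma \ref{lem covariance} ii) and Lemma \ref{lem star}.

Finally we estimate the contribution of $R$. Write $F_{12}'=\sum\alpha_ia_ib_i$ with $\alpha_i^2>\beta^3$, and $\psi_2=F_{12}'g$, where $g$ does not depend on $x_2$. Integrating in $x_2$ first, we bound the contribution by
\[
 \beta^{-3/2}\Big(\sum_i\int R(\alpha_ia_ig,\psi_3)^2\,d\mu\Big)^{1/2}\Big(\sum_i\int\eta_2(\alpha_ib_i\cdot g_2F_{23}')^2\,d\mu\Big)^{1/2}\,.
\]
The two arguments of $R$ depend on different variables, and their covariances are at most $\rho_1$ by Lemma \ref{lem covariance} i). So the first sum is at most $\beta^6c_1$. The second is $\lesssim c_2$ by \eqref{eq two families}, since $\rho_2$ has trace $\lesssim1$. Altogether we obtain $\beta^{3/2}(c_1c_2)^{1/2}\le\beta_\E^{1/2}\mathcal D$.

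This completes the proof of Proposition \ref{prop single}, and with it the proofs of Theorems \ref{thm graph} and \ref{thm main}. \qed

\end{document}
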